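\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\SI}{\operatorname{SI}}
\newcommand{\eps}{\varepsilon}
\newcommand{\fpras}{\mathsf{FPRAS}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}

\title{Sampling Spin Systems with Arbitrary Fields on Random Regular Graphs:\\ A Computational Threshold at the Kesten--Stigum Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
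On random regular graphs, many spin systems can be sampled efficiently far inside the non-uniqueness region, where they are hard on worst-case graphs. We determine where this advantage ends for ferromagnetic systems whose external fields are chosen after seeing the graph. For the Ising and Potts models at inverse temperature $\beta$, we give an $\fpras$ and a sampler on almost every $\Delta$-regular graph, valid for all fields, when $\sqrt{\Delta-1}\tanh\beta\le 1-\eps$ and $\Delta$ is large. Conversely, for every $\Delta\ge3$, the problem with $\sqrt{\Delta-1}\tanh\beta>1$ is NP-hard for the Potts model with $q\ge3$ colors and \#BIS-hard for the Ising model. The computational threshold is therefore, asymptotically in the degree, the Kesten--Stigum bound, which exceeds the uniqueness threshold by a factor of about $\sqrt\Delta$. The algorithm rests on a localization argument that extends spectral independence from small vertex sets to the whole graph. The reduction finds, inside a random graph, an induced subgraph that simulates a prescribed Ising instance of polynomial size.
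\end{abstract}

\section{Introduction}

For two-spin systems on worst-case graphs of maximum degree $\Delta$, the complexity of approximate counting is largely governed by uniqueness of the Gibbs measure on the $\Delta$-regular tree \cite{Sly,Cai}. Random graphs behave differently. Building on the polymer method of \cite{JKP}, Chen, Galanis, \v{S}tefankovi\v{c} and Vigoda \cite{CGSV} gave algorithms for colorings and independent sets of random regular bipartite graphs in most of the non-uniqueness region. Later work covers all fugacities for large degrees \cite{KOT,NP} and the antiferromagnetic Potts model at all temperatures \cite{LLY}.

These algorithms treat homogeneous models, whose dominant phases can be found in advance from tree recursions. They leave open how far the randomness of the graph by itself makes counting easy. We study this question by letting an adversary choose an external field at each vertex after the graph has been drawn. The resulting problem includes conditioning on any set of spins and passing to any induced subgraph. For ferromagnetic systems on random regular graphs, we show that it has a computational threshold, and we locate it.

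Let $\Omega\subset\R^r$ be a set of $q\ge2$ spins, scaled to have diameter $2$. For a graph $G=(V,E)$, a constant $\beta>0$ and fields $h_v:\Omega\to\R$, a configuration $\sigma\in\Omega^V$ has weight
\[
w(\sigma)=\exp\Big(\beta\sum_{uv\in E}\ip{\sigma_u}{\sigma_v}+\sum_{v\in V}h_v(\sigma_v)\Big).
\]
The partition function is $Z=\sum_\sigma w(\sigma)$, and the Gibbs distribution is $w/Z$. The Ising model is $\Omega=\{\pm1\}$. The ferromagnetic Potts model is given by a regular simplex, and then a monochromatic edge is favored by the factor $\e^{2\beta}$. Throughout, $\theta=\tanh\beta$.

The input consists of $G$ and the activities $\e^{h_v(s)}$, given as positive rationals. An $\fpras$ is a randomized algorithm that, given also $\xi>0$, estimates $Z$ within a factor $1\pm\xi$ with probability at least $3/4$, in time polynomial in the input length and $1/\xi$. It works \emph{on almost all $\Delta$-regular graphs} if, with probability $1-o(1)$ over a uniformly random $n$-vertex $\Delta$-regular graph, this guarantee holds for every choice of fields. Samplers with total variation error $\xi$ are defined in the same way.

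On general graphs, Goldberg and Jerrum \cite{GJ} showed that the Potts problem with $q\ge3$ is NP-hard. They also showed that the Ising problem is equivalent to \#BIS, the problem of approximately counting independent sets in bipartite graphs. For maximum degree $\Delta$, the Ising problem is tractable when $(\Delta-1)\theta<1$ \cite{ZLB} and \#BIS-hard when $(\Delta-1)\theta>1$ \cite{Cai}.

On random regular graphs, the closest earlier result is due to Koehler, Lee and Risteski \cite{KLR}. Their low-rank extension of the spectral condition of \cite{EKZ} handles the Ising model with arbitrary fields for $\beta<\frac{1}{4\sqrt{\Delta-1}}$; see \cite{AKV} for a refinement of that condition. Our first theorem raises the constant to $1$.

\begin{theorem}\label{thm:alg}
For every $\Omega$ and $\eps\in(0,1)$ there is $\Delta_0$ such that the following holds. If $\Delta\ge\Delta_0$ and $\theta\sqrt{\Delta-1}\le1-\eps$, then there are an $\fpras$ and a polynomial-time sampler for the model with arbitrary fields on almost all $\Delta$-regular graphs.
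\end{theorem}

Our second theorem shows that the constant $1$ is optimal, under standard assumptions.

\begin{theorem}\label{thm:hard}
Let $\Delta\ge3$ and $\theta\sqrt{\Delta-1}>1$. Suppose that there is an $\fpras$ for the model with arbitrary fields on almost all $\Delta$-regular graphs. Then \#BIS has an $\fpras$. If the model is the Potts model with $q\ge3$, then $\mathrm{NP}=\mathrm{RP}$.

For some constant $c>0$, both conclusions hold even if the $\fpras$ only handles fields that vanish outside a set of $n^{1-c}$ vertices.
\end{theorem}

The equation $(\Delta-1)\theta^2=1$ is the Kesten--Stigum bound \cite{KS} for the Ising model. It governs the Potts model too, because fields can restrict each vertex to two colors. The same bound appears in recent algorithms for the antiferromagnetic Ising model on random regular graphs \cite{BHLLR}. In our setting it is also the onset of hardness under worst-case complexity assumptions, although the graph is random.

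\begin{remark}
Theorem~\ref{thm:hard} holds for every degree, but Theorem~\ref{thm:alg} matches it only as $\Delta\to\infty$. We do not determine the threshold for each fixed $\Delta$. We also leave open the corresponding question for random regular bipartite graphs, and our results do not decide whether \#BIS has an $\fpras$. The fastest known algorithm for \#BIS takes time $\exp(\widetilde O(n^{1/3}))$ \cite{LY}.
\end{remark}

\section{Proof Outline}

\subsection{Preliminaries: random graphs and spectral independence}

The parameters $\Omega,\beta,\Delta$ are fixed and efficiently computable, and $n$ is large. Our algorithms compute real numbers to polynomially many bits, and we suppress the resulting exponentially small errors. Translating $\Omega$ only changes the fields, so we assume $0\in\Omega$. Then $|s|\le2$ for all $s\in\Omega$.

We generate $G$ by a uniform perfect matching of $\Delta n$ half-edges. The result is simple with probability bounded away from zero, and is then uniform. Hence events of probability $1-o(1)$ transfer to the uniform model. Let $A$ be the adjacency matrix and $\bar A=A-\frac\Delta n\mathbf 1\mathbf 1^{\top}$. Friedman's theorem \cite{Friedman} implies that $\norm{\bar A}\le2\sqrt\Delta$ for almost all $G$.

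A \emph{pinning} of a distribution on $\Omega^V$ is its conditional distribution given the spins of some vertices. The other vertices are \emph{free}. We use the following form of spectral independence \cite{ALO}.

\begin{definition}
For a distribution $\nu$ on $\Omega^V$, let $\SI(\nu)$ be the least $C\ge1$ such that
\[
\Var_\nu\Big(\sum_v f_v(\sigma_v)\Big)\le C\sum_v\Var_\nu(f_v(\sigma_v))\qquad\text{for all }f_v:\Omega\to\R.
\]
\end{definition}

For any function $f$, put $f_v=\E[f\mid\sigma_v]$. Applying Cauchy--Schwarz to $\sum_v\Var f_v=\Cov(f,\sum_vf_v)$ gives
\begin{equation}\label{eq:dual}
\sum_v\Var_\nu(\E[f\mid\sigma_v])\le\SI(\nu)\Var_\nu f.
\end{equation}

\begin{lemma}\label{lem:mix}
Suppose that $\mu$ is given by positive weights computable in polynomial time, and that all its pinnings have $\SI\le C$ for a constant $C$. Then $\mu$ has a polynomial-time sampler and its normalizing constant has an $\fpras$.
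\end{lemma}
\begin{proof}
This is standard. By \eqref{eq:dual}, revealing a random one of $k$ free vertices retains, in expectation, a fraction $1-C/k$ of the variance of any function. So the heat-bath dynamics on random sets of $\lceil2C\rceil$ vertices has spectral gap at least $\prod_{k=\lceil2C\rceil+1}^n(1-C/k)\ge n^{-2C}$. The same holds under every pinning, and counting follows by self-reduction \cite{JVV}.
\end{proof}

\subsection{Our approach: freezing, small sets and simulation}

As in \cite{KLR}, we first remove the top eigenvector of $A$ by a Gaussian integral. For $z\in\R^r$ and $t\in[0,1]$, put $h^z_v(s)=h_v(s)+\ip zs$ and
\[
\mu_{z,t}(\sigma)\propto\exp\Big(\frac{t\beta}2\sum_{u,v}\bar A_{uv}\ip{\sigma_u}{\sigma_v}+\sum_vh_v^z(\sigma_v)\Big).
\]
Let $w_z(\sigma)$ be the right-hand side at $t=1$, and let $Z_z=\sum_\sigma w_z(\sigma)$. With $R=\sqrt{\beta\Delta}$, we have
\begin{equation}\label{eq:HS}
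w(\sigma)=\Big(\frac{n}{2\pi R^2}\Big)^{r/2}\int\e^{-n|z|^2/(2R^2)}\,w_z(\sigma)\,dz.
\end{equation}

The distributions $\mu_{z,1}$ resemble spin glasses, and we do not try to sample all of them. The values of $z$ that matter are identified by the elementary function
\[
\Phi(z)=\frac1n\sum_v\max_{s\in\Omega}h^z_v(s)-\frac{|z|^2}{2R^2}.
\]
Put $C_\Omega=15+2\log q+2r$, and call $z$ \emph{dominant} if $\Phi(z)\ge\max\Phi-C_\Omega$. Given $z$, let $a_v$ maximize $h_v^z$, and call $v$ \emph{flipped} in $\sigma$ if $\sigma_v\ne a_v$.

\begin{definition}
A \emph{$\kappa$-restriction} of a distribution is obtained by pinning a set $P$, choosing $T\subseteq V\setminus P$ with $|T|\le4\kappa|P|$, and multiplying the weight of each configuration by $1/\kappa$ for every flipped vertex in $T$.
\end{definition}

In the next two lemmas we assume the hypotheses of Theorem~\ref{thm:alg} and set $\kappa=\Delta^{-1/20}$. Their conclusions hold for almost all $G$, simultaneously for all fields and all $t\in[0,1]$. The first says that a dominant $z$ freezes nearly every vertex, however the fields were chosen.

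\begin{lemma}\label{lem:sparse}
If $\beta\ge\frac1{8\sqrt\Delta}$ and $z$ is dominant, then in every $\kappa$-restriction of $\mu_{z,t}$ the expected number of free flipped vertices is at most $\kappa^4n$.
\end{lemma}

The second is where the Kesten--Stigum bound enters. On every small set, $\bar A$ is close in operator norm to the adjacency matrix of a forest. Forests are spectrally independent below that bound.

\begin{lemma}\label{lem:small}
For every $z$, each $\kappa$-restriction of $\mu_{z,t}$ with at most $6\kappa n$ free vertices has $\SI\le8/\eps^2$. If $\beta\le\frac1{8\sqrt\Delta}$, then every pinning of $\mu_{z,t}$ has $\SI\le2$.
\end{lemma}

The flipped vertices are few, but they are not confined to any fixed small set. The following general statement bridges this gap.

\begin{lemma}\label{lem:local}
Let $C\ge1$ and $0<\kappa\le\frac1{100C}$, and let $n$ be sufficiently large in terms of $C,\kappa$. Fix $a\in\Omega^V$. Let $(\mu_t)_{t\in[0,1]}$ be a continuous family of distributions with full support on $\Omega^V$, where $\mu_0$ is a product. Suppose that every $\kappa$-restriction $\nu$ of every $\mu_t$ satisfies:
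\begin{enumerate}
\item[(i)] if $\nu$ has at most $6\kappa n$ free vertices, then $\SI(\nu)\le C$;
\item[(ii)] the expected number of free flipped vertices under $\nu$ is at most $\kappa^4n$.
\end{enumerate}
Then every pinning of $\mu_1$ has $\SI\le2C$.
\end{lemma}

Above the Kesten--Stigum bound, the total spin on the leaves of a tree with $n^{1-c}$ vertices can fluctuate on the scale $\sqrt n$. The random edges between such trees then produce strong interactions. We use these to simulate
\[
Z_{K,b}=\sum_{s\in\{\pm1\}^m}\exp\Big(\sum_{i<j}K_{ij}s_is_j+\sum_ib_is_i\Big).
\]

\begin{lemma}\label{lem:sim}
Assume the hypotheses of Theorem~\ref{thm:hard}, in either form. Given integers $K_{ij},b_i\in[-m,m]$, a randomized algorithm can estimate $Z_{K,b}$ within a factor $1+O(1/m)$, with probability at least $3/4$ and in time polynomial in $m$, in each of these cases:
\begin{enumerate}
\item[(a)] all $K_{ij}\ge0$;
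\item[(b)] the model is Potts with $q\ge3$, all $K_{ij}\le0$, and a proper $3$-coloring of the graph $\{ij:K_{ij}\ne0\}$ is given.
\end{enumerate}
\end{lemma}

We prove these four lemmas in Sections~\ref{sec:sparse}--\ref{sec:sim}. First we deduce the theorems.

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
By Lemmas~\ref{lem:sparse}, \ref{lem:small} and~\ref{lem:local}, every pinning of $\mu_{z,1}$ has $\SI\le16/\eps^2$ when $z$ is dominant. By Lemma~\ref{lem:mix}, we can then sample from $\mu_{z,1}$ and estimate $Z_z$.

If $\xi<\e^{-n}$, use brute force. Otherwise let $\mathcal G$ consist of the points of $(\xi/n^2)\mathbb Z^r$ with norm at most $2R^2+3R$. For each $\sigma$, the integrand in \eqref{eq:HS} is a Gaussian with covariance $(R^2/n)I$ and center of norm at most $2R^2$. Its Riemann sum over $\mathcal G$ therefore has relative error $O(\xi/n+\e^{-2n})=o(\xi)$. The size of $\mathcal G$ is polynomial in $n/\xi$ and at most $\e^{2rn}$.

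For large $\Delta$ we have $\norm{\beta\bar A}\le3$, so
\begin{equation}\label{eq:quad}
\Big|\frac\beta2\sum_{u,v}\bar A_{uv}\ip{\sigma_u}{\sigma_v}\Big|\le6n\qquad\text{for all }\sigma.
\end{equation}
Thus the weight $\omega_z=\e^{-n|z|^2/(2R^2)}Z_z$ satisfies $|\log\omega_z-n\Phi(z)|\le(6+\log q)n$. Discard the grid points with $\Phi(z)<\max_{\mathcal G}\Phi-(C_\Omega-1)$. They carry at most a fraction $\e^{-2n}$ of the total weight.

The first term of $\Phi$ is $2$-Lipschitz, so $\Phi$ is maximized at a point of norm at most $2R^2$. Hence $\max_{\mathcal G}\Phi=\max\Phi-o(1)$, and all remaining grid points are dominant. Estimating their weights gives $Z$. To sample, choose a remaining $z$ with probability proportional to its estimated weight, and sample from $\mu_{z,1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
Consider a bipartite graph with $m_0$ vertices. Encode occupation by $+1$ on the left and by $-1$ on the right. Give an edge $uv$, with $u$ on the left, the factor $\exp(K(s_us_v-s_u+s_v-1))$. This is $\e^{-4K}$ if both ends are occupied, and $1$ otherwise. For $K=m_0+\lceil1/\xi\rceil$, the total weight is the number of independent sets up to relative error $\xi/4$. Add polynomially many isolated vertices, so that $m\ge m_0K$ and $m\xi$ is large. Lemma~\ref{lem:sim}(a) now gives an $\fpras$ for \#BIS.

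For the second claim, note that subdividing every edge of a graph twice makes it $3$-colorable and increases the maximum cut by twice the number of edges. So Max-Cut is NP-hard on graphs with a given $3$-coloring. Put $K_{ij}=-m$ on the edges of such a graph, and $b=0$. Each additional cut edge multiplies the weight by $\e^{2m}$, and there are $2^m$ configurations. The estimate of Lemma~\ref{lem:sim}(b) therefore determines the maximum cut. This gives $\mathrm{NP}\subseteq\mathrm{BPP}$, and hence $\mathrm{NP}=\mathrm{RP}$.
\end{proof}

\section{Freezing at dominant points: Proof of Lemma~\ref{lem:sparse}}\label{sec:sparse}

Let $L=52/\kappa^4=52\Delta^{1/5}$. Call $v$ \emph{soft} if some $s\ne a_v$ has $h_v^z(s)\ge h_v^z(a_v)-L$, and let $\rho$ be the fraction of soft vertices. Let $\delta_0$ be the minimum distance between two points of $\Omega$.

We perturb $z$ to $z+Rg$, where $g$ is a standard Gaussian vector. By convexity, this does not decrease the expectation of $\max_sh_v^z(s)$ for any $v$. For a soft $v$ with competing spin $s$, the expected increase is at least
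\[
R\,\E\max\{\ip g{a_v},\ip gs\}-L=\frac{R|a_v-s|}{\sqrt{2\pi}}-L\ge\frac{R\delta_0}3-L.
\]
The term $|z|^2/(2R^2)$ increases by $r/2$ in expectation. Since $z$ is dominant, we get $\rho(R\delta_0/3-L)\le C_\Omega+r/2$. Now $R\ge\Delta^{1/4}/3$, so for large $\Delta$ we have $\rho=O_\Omega(\Delta^{-1/4})\le\kappa^4/2$.

Let $\nu$ be a $\kappa$-restriction of $\mu_{z,t}$, and let $\nu_0$ be the same restriction of the product distribution $\mu_{z,0}$. By \eqref{eq:quad}, $\nu\le\e^{12n}\nu_0$ pointwise. Under $\nu_0$, a free vertex that is not soft is flipped with probability at most $q\e^{-L}/\kappa\le\e^{-L/2}$. If $Y$ counts the flipped vertices of this kind, Jensen's inequality gives
\[
\tfrac L2\,\E_\nu Y\le\log\E_\nu\e^{LY/2}\le12n+n\log2\le13n.
\]
So $\E_\nu Y\le\kappa^4n/2$. Adding the soft vertices proves the lemma.\qed

\section{Spectral independence on small sets: Proof of Lemma~\ref{lem:small}}

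We split the interaction into a forest and a matrix of small norm. A splitting of this type was used by Liu, Mohanty, Rajaraman and Wu \cite{LMRW} for sparse random Ising models. Here we need it for all small sets at once, with a remainder of norm $o(\sqrt\Delta)$.

\subsection{Forests and their perturbations}

\begin{lemma}\label{lem:forest}
If $\theta\sqrt\Delta<1$, then the model on a forest of maximum degree $\Delta$, with any fields and inverse temperature in $[0,\beta]$, has $\SI\le(1-\theta\sqrt\Delta)^{-2}$.
\end{lemma}
\begin{proof}
Let $uv$ be an edge. The conditional laws of $\sigma_v$ given two values of $\sigma_u$ have a likelihood ratio lying in some interval $[x,x\e^{4\beta}]$, because $\Omega$ has diameter $2$. Their total variation distance is thus at most
\[
\frac{(1-x)(x\e^{4\beta}-1)}{x(\e^{4\beta}-1)}\le\tanh\beta=\theta.
\]
The same holds with $u,v$ exchanged. So the reversible chain that passes from $\sigma_u$ to $\sigma_v$ and back has second eigenvalue at most $\theta^2$. Equivalently, conditional expectation across an edge has $L^2$ norm at most $\theta$ on centered functions. By the Markov property, functions of $\sigma_u$ and $\sigma_w$ have correlation at most $\theta^{\mathrm{dist}(u,w)}$ in absolute value.

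Root each tree, and let $P_{uv}=1$ if $v$ is the parent of $u$ and $0$ otherwise. Then $\norm P\le\sqrt\Delta$. The matrix $(\theta^{\mathrm{dist}(u,w)})$ is entrywise at most $(I-\theta P)^{-1}(I-\theta P^\top)^{-1}$, as one sees from the term given by the last common ancestor. Its norm is therefore at most $(1-\theta\sqrt\Delta)^{-2}$.
\end{proof}

The next proof follows Bauerschmidt and Bodineau \cite{BB}.

\begin{lemma}\label{lem:perturb}
Suppose that $\nu$ has $\SI\le C$ after the addition of any fields, and let $J$ be symmetric with $\norm J\le\frac1{4C}$. Then $\nu'(\sigma)\propto\nu(\sigma)\exp(\frac12\sum_{u,v}J_{uv}\ip{\sigma_u}{\sigma_v})$ has $\SI\le2C$.
\end{lemma}
\begin{proof}
A multiple of the identity can be absorbed in the fields, so assume $0\preceq J\preceq\frac1{2C}I$. Let $J$ act on each of the $r$ coordinates. Draw $\sigma\sim\nu'$ and observe $y=J^{1/2}\sigma+g$, with $g$ standard Gaussian. Given $y$, the law of $\sigma$ is $\nu$ with additional fields. Since $\Var\ip b{\sigma_v}\le|b|^2$ for all $b$, we get $\Cov(\sigma\mid y)\preceq CI$.

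The negative log-density of $y$ has Hessian $I-J^{1/2}\Cov(\sigma\mid y)J^{1/2}\succeq I/2$. By the Brascamp--Lieb inequality \cite{BrL}, $y$ satisfies a Poincar\'e inequality with constant $2$. Hence, for any $f$,
\[
\Var(\E[f\mid y])\le2\,\E\big|J^{1/2}\Cov(\sigma,f\mid y)\big|^2\le\E\Var(f\mid y).
\]
For $f=\sum_vf_v(\sigma_v)$, this gives $\Var f\le2\,\E\Var(f\mid y)\le2C\sum_v\Var f_v$.
\end{proof}

\subsection{Small subgraphs of a random regular graph}

We use the following result of Bilu and Linial \cite[Lemma 3.3]{BL}. Let $M$ be a symmetric matrix with zero diagonal and absolute row sums at most $D$. If $|\mathbf1_X^\top M\mathbf1_Y|\le\alpha\sqrt{|X||Y|}$ for all disjoint $X,Y$, where $\alpha\le D$, then $\norm M=O(\alpha(1+\log(D/\alpha)))$. Implicit constants in this subsection are absolute.

\begin{lemma}\label{lem:decomp}
Let $\Delta$ be large, $\delta=6\Delta^{-1/20}$ and $\gamma=\delta^{1/3}$. For almost all $\Delta$-regular $G$, every $S\subseteq V$ with $|S|\le\delta n$ carries a forest $F\subseteq G[S]$ such that
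\[
\norm{\bar A_S-A_F}=O\big(\sqrt{\gamma\Delta}\,\log^{3/2}\Delta\big).
\]
Here $\bar A_S$ is the principal submatrix on $S$, and $A_F$ is the adjacency matrix of $F$.
\end{lemma}
\begin{proof}
We first establish two properties of almost all $G$.

\emph{Discrepancy.} For all disjoint $X,Y$ with $|X|\le|Y|\le\delta n$, the number of edges between them satisfies
\begin{equation}\label{eq:disc}
\Big|e(X,Y)-\tfrac\Delta n|X||Y|\Big|=O\Big(\sqrt{\delta\Delta\log\Delta\,|X||Y|}+|Y|\log\Delta\Big).
\end{equation}
Indeed, for $w\le2n/\Delta^3$, the expected number of $w$-sets spanning at least $2w$ edges is at most $\binom nw\binom{\Delta w}{2w}(2w/n)^{2w}\le(\e^3\Delta^2w/n)^w$. These bounds sum to $o(1)$, which gives \eqref{eq:disc} for $|Y|\le n/\Delta^3$.

For larger $Y$, condition on the pairs of half-edges inside $X$. Then $e(X,Y)$ is hypergeometric with mean $\bar e=e(X,V\setminus X)|Y|/(n-|X|)\le2\delta\Delta|X|$. By Bernstein's inequality, which applies without replacement \cite{Hoeffding}, it deviates from $\bar e$ by more than $\sqrt{2\bar e s}+s$ with probability at most $2\e^{-s}$. Take $s=3|Y|\log(\e\Delta^3)$. There are at most $(\e\Delta^3)^{2y}$ pairs with $|Y|=y$, so a union bound applies. Finally, $\norm{\bar A}\le2\sqrt\Delta$ gives $|\bar e-\frac\Delta n|X||Y||\le4\delta\sqrt{\Delta|X||Y|}$. This proves \eqref{eq:disc}.

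\emph{Expansion.} Every set $X$ of size $x\le16\gamma n/\Delta$ has at least $(1-400\gamma)\Delta x$ neighbors. To see this, write $x=16\gamma un/\Delta$ with $u\le1$, and pair the half-edges of $X$ one at a time. A step is wasted if it reaches $X$ or a neighbor already found. This has conditional probability at most $2\Delta x/n=32\gamma u$, and it uses at most two half-edges of $X$. The probability that some $X$ of size $x$ wastes at least $200\gamma\Delta x$ steps is at most
\[
\Big(\frac{\e\Delta}{16\gamma u}\Big)^x\Big(\frac u2\Big)^{200\gamma\Delta x}\le\Big(\frac u2\Big)^x.
\]
These bounds also sum to $o(1)$.

Now fix $S$, and let $H$ be the set of its vertices with more than $\gamma\Delta$ neighbors in $S$. The vector $\bar A\mathbf1_S$ has squared norm at most $4\Delta\delta n$, and its entries on $H$ are at least $\gamma\Delta/2$. So $|H|\le16\gamma n/\Delta$.

By expansion and Hall's theorem, we can assign to each vertex of $H$ a set of $\lfloor(1-400\gamma)\Delta\rfloor$ neighbors, with these sets pairwise disjoint. Keep the corresponding edges that lie in $G[S]$. Each vertex is assigned at most once, so each component contains at most one cycle. Deleting one edge from each cycle gives a forest $F$. All edges of $F$ meet $H$, and $G[S]-F$ has maximum degree $O(\gamma\Delta)$.

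Write $\bar A_S-A_F=M_1+M_2+M_3$. Here $M_1$ is the off-diagonal part of $\bar A_{S\setminus H}$, and $M_2$ is the adjacency matrix of the edges of $G[S]-F$ that meet $H$. The matrix $M_3$ contains the remaining terms $-\Delta/n$, so
\[
\norm{M_3}\le\tfrac\Delta n\big(1+\sqrt{2|H||S|}\big)=O(\sqrt{\gamma\Delta}).
\]

Let $X,Y\subseteq S$ be disjoint with $|X|\le|Y|$, and let $i\in\{1,2\}$. The degree bound gives $|\mathbf1_X^\top M_i\mathbf1_Y|=O(\gamma\Delta|X|)$. The same quantity is also bounded by the right-hand side of \eqref{eq:disc}. For $i=2$, this follows by applying \eqref{eq:disc} to $(X\cap H,Y)$ and $(X,Y\cap H)$, and using $\Delta|H|/n\le1$. Since
\[
\min\{\gamma\Delta|X|,\ |Y|\log\Delta\}\le\sqrt{\gamma\Delta\log\Delta\,|X||Y|},
\]
the Bilu--Linial bound applies to $M_1$ and $M_2$ with $\alpha=O(\sqrt{\gamma\Delta\log\Delta})$ and $D=2\Delta$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:small}]
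A restriction with free set $S$ is a model on $S$ with interaction matrix $t\beta\bar A_S$ and some fields. For $|S|\le6\kappa n$, take $F$ from Lemma~\ref{lem:decomp}. For large $\Delta$ we have $\theta\sqrt\Delta\le1-\eps/2$ and $\beta\norm{\bar A_S-A_F}\le\eps^2/16$. Lemmas~\ref{lem:forest} and~\ref{lem:perturb} give $\SI\le8/\eps^2$. If $\beta\le\frac1{8\sqrt\Delta}$, then $\norm{t\beta\bar A_S}\le1/4$ for every $S$, and we apply Lemma~\ref{lem:perturb} to a product distribution.
\end{proof}

\section{From small sets to the whole graph: Proof of Lemma~\ref{lem:local}}

We reveal most of the spins while losing little variance. The procedure is an adaptive version of the one-sided localization behind field dynamics \cite{CFYZ,CE}. Its analysis is a bootstrap, in the spirit of the trickle-down arguments of \cite{AKV}.

Let $C_t$ be the maximum of $\SI$ over the finitely many $\kappa$-restrictions of $\mu_t$. By full support, $C_t$ is continuous in $t$, and $C_0=1$. It therefore suffices to prove that
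\begin{equation}\label{eq:boot}
C_t\le4C\quad\Longrightarrow\quad C_t\le2C.
\end{equation}
Assume $C_t\le4C$, and let $\nu$ be a $\kappa$-restriction of $\mu_t$, with sets $P$ and $T$. By (i), we may assume that it has more than $6\kappa n$ free vertices. Draw a hidden configuration $\sigma\sim\nu$. An observer learns about $\sigma$ in two stages, and updates $P$ and $T$ along the way.

In the first stage, repeat the following $\lceil\sqrt n\rceil$ times. Reveal the spin of a uniformly random free vertex, and move that vertex to $P$, removing it from $T$ if necessary. Afterwards $D:=4\kappa|P|-|T|$ is at least $4\kappa\sqrt n$.

In the second stage, call $v\notin P\cup T$ \emph{eligible} if its current conditional probability of being flipped is at most $\kappa^3$. Stop with \emph{success} if fewer than $\kappa n$ vertices are eligible. Otherwise, stop with \emph{failure} if $D<1$. Otherwise choose an eligible $v$ uniformly, and toss a hidden coin that shows heads with probability $1-\kappa$.
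\begin{itemize}
\item If the coin shows heads and $\sigma_v=a_v$, announce this and add $v$ to $P$.
\item In all other cases, add $v$ to $T$ without saying which case occurred.
\end{itemize}
The second outcome has likelihood $1$ if $v$ is flipped and $\kappa$ if it is not. So the observer's conditional distribution is always a $\kappa$-restriction of $\mu_t$, and has $\SI\le4C$. The second stage has at most $n$ steps. Let $\nu^*$ be the final conditional distribution.

\emph{Little variance is lost.} Let $f$ be any function. By \eqref{eq:dual}, the first stage retains in expectation a fraction $1-o(1)$ of its variance. In a step of the second stage, let $x_v$ indicate that $v$ is flipped and let $I$ indicate the first outcome. Under the current distribution we have $\Var I\ge\kappa/2$, so the expected loss is
\[
\frac{\Cov(f,I)^2}{\Var I}\le\frac2\kappa\Cov(f,x_v)^2\le2\kappa^2\Var(\E[f\mid\sigma_v]).
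\]
Average over the eligible vertices, of which there are at least $\kappa n$. By \eqref{eq:dual}, the step loses at most a fraction $8C\kappa/n$ of the current variance. Since $8C\kappa\le0.08$,
\begin{equation}\label{eq:keep}
\E\Var_{\nu^*}f\ge0.9\Var_\nu f.
\end{equation}

\emph{Success leaves a small set.} On success, a free vertex is in $T$, or is eligible, or has flip probability above $\kappa^3$. These classes have sizes at most $4\kappa n$, $\kappa n$ and, by (ii), $\kappa n$. Hence $\SI(\nu^*)\le C$ by (i).

\emph{Failure is unlikely, even given one spin.} Condition on a configuration $\sigma$ in which at most $\kappa^2n$ of the initially free vertices are flipped. Each step of the second stage then adds a vertex to $T$ with conditional probability at most $\kappa+\kappa^2n/(\kappa n)=2\kappa$. So the increments of $D$ lie in $[-1,1]$ and have conditional mean at least $4\kappa(1-2\kappa)-2\kappa\ge\kappa$. It follows that $\e^{-\kappa D}$ is a supermartingale, and failure has probability at most $\e^{-\kappa(4\kappa\sqrt n-1)}=o(1)$.

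Pinning one more vertex of $\nu$ gives another $\kappa$-restriction. By (ii) and Markov's inequality, for every $v$,
\begin{equation}\label{eq:fail}
\Pr(\text{failure}\mid\sigma_v)\le\kappa^2+o(1)\le0.1.
\end{equation}

Now let $f=\sum_vf_v(\sigma_v)$ with $\E_\nu f_v=0$. Failure is determined by the observations, so \eqref{eq:fail} gives
\[
\E[\mathbf1_{\rm failure}\Var_{\nu^*}f_v]\le\E[\mathbf1_{\rm failure}\,f_v(\sigma_v)^2]\le0.1\Var_\nu f_v.
\]
Using $\SI(\nu^*)\le C$ on success and $\SI(\nu^*)\le4C$ on failure, we obtain $\E\Var_{\nu^*}f\le1.4\,C\sum_v\Var_\nu f_v$. Together with \eqref{eq:keep}, this gives $\SI(\nu)\le2C$ and proves \eqref{eq:boot}.\qed

\section{Hardness from simulation: Proof of Lemma~\ref{lem:sim}}\label{sec:sim}

As in Sly's reduction \cite{Sly}, each spin of the given instance is represented by a gadget with two phases. Here the gadgets and the edges between them must be found inside a random graph. Our construction is consistent with the known bound of about $\sqrt{\Delta-1}$ on the non-backtracking spectral radius of small subgraphs of near-Ramanujan graphs \cite{HMMP}.

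Put $d=\Delta-1$, so that $d\theta^2>1$. Implicit constants may depend on $\Delta$ and $\beta$, except in Lemma~\ref{lem:pairing}. We may assume that $m$ is large.

\subsection{Trees inside the random graph}

Given $n$, let $k$ be least such that $\Lambda:=(d\theta)^k\ge\sqrt n$. Since $d\theta^2>1$ and $\theta<1$, there is a constant $c_0>0$ such that, for large $n$,
\begin{equation}\label{eq:params}
(k+1)\max\{d^k,\ \Lambda^2\theta^{2k}\}\le n^{1-c_0}.
\end{equation}
Let $M=m^8$, and choose an even $n$, polynomial in $m$, with $n^{c_0}\ge m^{40}$.

The reduction generates $G$ itself. It takes $m$ groups of $M$ roots, and grows a $d$-ary tree of depth $k$ from each root by pairing half-edges one at a time. Each vertex at depth $k$, called a \emph{leaf}, reserves one half-edge as its \emph{port}. The other half-edges of leaves and the spare half-edges of roots are also paired. The vertices that they reach count as discovered, but do not join a tree. Whenever a pairing reaches a previously discovered vertex, both ends are \emph{spoiled} and no child is created. Finally, delete all spoiled vertices and their descendants.

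Let $F$ be the resulting forest. Its ports are unpaired, all its other half-edges are paired, and the exposed edges between its vertices are exactly its tree edges. There are $O(mMd^k)$ pairings, so each prospective leaf is lost with probability $O(kmMd^k/n)=o(1/m)$. By Markov's inequality, with probability $1-o(1)$ every group keeps at least half of its $Md^k$ leaves.

We condition on such an exposure. There remain $N=(1-o(1))\Delta n$ half-edges, which are matched uniformly. Among them are $\ell\le mMn^{1-c_0}$ ports. An edge that pairs two ports is called a \emph{link}.

We will use the Ising model on $F$ together with a chosen subset of the links. Let us explain how the assumed $\fpras$ estimates its partition function, with arbitrary fields.

For an unwanted link, remove one of its leaves and give that leaf's parent the field obtained by summing the leaf out. Up to a known factor, this leaves an Ising model on an induced subgraph $G[U]$. By large fields, restrict the vertices of group $i$ to two spins $o_i\pm e_i\in\Omega$ with $|e_i|=1$, and pin all outside neighbors of $U$. Cancel the resulting single-vertex terms by further fields. An edge between groups $i$ and $j$ then has weight proportional to $1+\theta_{ij}\sigma_u\sigma_v$, where now $\sigma_u,\sigma_v\in\{\pm1\}$ and $\theta_{ij}=\tanh(\beta\ip{e_i}{e_j})$. The rest of $G$ contributes a factor that we estimate by a second call, with $U$ pinned as well. Both calls use nonzero fields on at most $n^{1-c_0/2}$ vertices.

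In case (a), use the same pair of spins for every group, so $\theta_{ij}=\theta$. In case (b), use the ordered color pairs $(1,2),(2,3),(3,1)$ according to the given $3$-coloring. Distinct pairs have $\ip{e_i}{e_j}=-1/2$. In both cases $\theta_{ii}=\theta$, and whenever $K_{ij}\ne0$, the number $\theta_{ij}$ is a nonzero constant of the same sign.

\subsection{A gadget with two phases}

Let $\E_0$ denote expectation under the zero-field Ising model on $F$. Let $X_i$ be the sum of the leaf spins in group $i$, and put
\[
\lambda_i(x)=\frac1M\log\E_0\exp(xX_i/\Lambda).
\]
The law of $X_i$ can be computed by dynamic programming.

Reveal the spins from the roots downwards. A vertex at depth $j$ contributes a martingale increment of $X_i/\Lambda$ whose range is at most $2(d\theta)^{-j}$. Given the first $j$ levels below the roots, the conditional mean of $X_i/\Lambda$ is at most $M\theta^{-j}$ in absolute value. Since $d\theta^2>1$, Hoeffding's lemma gives
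\begin{equation}\label{eq:growth}
\lambda_i(x)=O(x^2),\qquad\lambda_i(x)\le\theta^{-j}|x|+O\big((d\theta^2)^{-j}x^2\big)\quad\text{for }0\le j\le k.
\end{equation}

\begin{lemma}\label{lem:well}
One can compute $\alpha_i,J_i=\Theta(1)$ with the following property. Put $\zeta_i=X_i/(\alpha_iM\Lambda)$, and let $\pi_i$ be the law of $X_i$ reweighted by $\exp(J_iX_i^2/(2M\Lambda^2))$. Then $\pi_i$ is symmetric and
\[
\pi_i\big(\big||\zeta_i|-1\big|\ge\eta\big)=O\big(\e^{-\Omega(M\eta^2)}\big)\qquad\text{for all }\eta>0.
\]
\end{lemma}
\begin{proof}
Drop the index $i$. The function $\lambda$ is even and convex. The GHS inequality \cite{GHS} says that third joint cumulants of ferromagnetic Ising spins are nonpositive under nonnegative fields. So $\lambda'$ is concave on $[0,\infty)$.

At least half of the leaves survive. Jensen's inequality given the root spins, followed by convexity of $\log\cosh$, gives $\lambda(1)\ge\log\cosh\frac12$. Hence $\lambda'(1)\ge1/10$. By \eqref{eq:growth} and $\lambda'(x)\le\lambda(2x)/x$, there is a constant $x_0\ge1$ with $\lambda'(x_0)\le x_0/20$. For $x\ge x_0$, concavity gives $\lambda''(x)\le\lambda'(x)/x\le1/20$, and then
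\begin{equation}\label{eq:strict}
\lambda'(x)-x\lambda''(x)\ge\lambda'(1)-\lambda''(x)\ge1/20.
\end{equation}

Set $x_1=x_0+1$, $\alpha=\lambda'(x_1)$ and $J=x_1/\alpha$, so that $20\le J\le10x_1$. Let $\psi(y)=\lambda(y)-y^2/(2J)$. Its derivative is concave on $[0,\infty)$ and vanishes at $0$ and $x_1$. Integrating the derivative of $\lambda'(x)/x$ and using \eqref{eq:strict} gives $\psi'(x_0)\ge1/(20x_1^2)$. Also $\psi''\ge-1/J$. These facts imply that, for a constant $c_1>0$,
\[
c_1(y-x_1)^2\le\psi(x_1)-\psi(y)\le(y-x_1)^2\qquad\text{for all }y\ge0.
\]

Draw $X\sim\pi$, and let $y=x_1\zeta+g\sqrt{J/M}$ with $g$ an independent standard Gaussian. Completing the square shows that $y$ has density proportional to $\e^{M\psi(y)}$. So $|y|-x_1$ has Gaussian tails on the scale $M^{-1/2}$. So does the added noise, and the claim follows.
\end{proof}

Define
\[
W(\sigma)=\exp\Big(\sum_i\frac{J_iX_i^2}{2M\Lambda^2}+\sum_{i<j}K_{ij}\zeta_i\zeta_j+\sum_ib_i\zeta_i\Big),\qquad Z^*=\E_0W.
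\]
Under $\prod_i\pi_i$, write $\zeta_i=s_i(1+\eta_i)$ with $\eta_i=|\zeta_i|-1$. The signs $s_i$ are uniform and independent of the $\eta_i$. Replacing $\zeta$ by $s$ changes the last two sums by at most $m^2\sum_i(|\eta_i|+\eta_i^2)$. Lemma~\ref{lem:well} and $M=m^8$ give $\E\exp(m^2(|\eta_i|+\eta_i^2))=1+O(m^{-2})$. Using Jensen's inequality for the lower bound, we obtain
\begin{equation}\label{eq:Zstar}
Z^*=(1+O(1/m))\,2^{-m}Z_{K,b}\prod_i\E_0\exp\Big(\frac{J_iX_i^2}{2M\Lambda^2}\Big).
\end{equation}
The product is computable, so it remains to estimate $Z^*$.

\subsection{Averaging over a random matching}

\begin{lemma}\label{lem:pairing}
There are absolute constants $C,\eps_0>0$ such that the following holds. Consider a uniform perfect matching on $N$ points, and a set $P$ of $\ell\le\eps_0N$ of them. Let $(c_{uv})$ be symmetric with entries in $[-1,3]$, vanishing on the diagonal and outside $P\times P$. Put $r_u=\sum_vc_{uv}$, $S=\sum_ur_u$ and $Q=\sum_ur_u^2$. Then
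\[
\Big|\log\E\prod_{uv\text{ matched}}(1+c_{uv})-\frac S{2N}\Big|\le\Psi:=\frac{CQ+C^2\ell^2}{N^2}.
\]
\end{lemma}
\begin{proof}
We use induction on $\ell$, the case $\ell=0$ being trivial. Choose $u\in P$ uniformly, let $v$ be its partner, and write $c=c_{uv}$. Remove $u$ and $v$. If $v\in P$, add a point with a zero row to $P$, so that the new parameters are always $N-2$ and $\ell-1$. Denote the new quantities by primes, and put
\[
\alpha=\frac{S'}{2(N-2)}-\frac S{2N}=\frac{S/N-r_u-r_v+c}{N-2},\qquad\gamma=\Psi'-\Psi.
\]
Since $1+c\ge0$, it suffices to show that
\begin{equation}\label{eq:induct}
\E[(1+c)\e^{\alpha+\gamma}]\le1\le\E[(1+c)\e^{\alpha-\gamma}].
\end{equation}

Let $\omega=(Q/\ell+\ell)/N^2$. We have $|r_w|\le3\ell$, $S^2\le\ell Q$, $\E c^2=O(\ell/N)$, and
\[
\E c=\frac{S}{\ell(N-1)},\quad\E r_u=\frac S\ell,\quad\E r_v=\frac{S-S/\ell}{N-1},\quad\E[cr_u]=\E[cr_v]=\frac Q{\ell(N-1)}.
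\]
It follows that $\E c+\E\alpha$, $\E[c\alpha]$ and $\E\alpha^2$ are all $O(\omega)$.

Next let $y_w=r_w^2+2\sum_xc_{wx}r_x$. Expanding the squares gives $Q'-Q=-y_u-y_v+O(\ell)$. We have $\sum_wy_w=3Q$ and $|y_w|=O(\ell^2)$. The matrix $(c_{wx})$ has norm at most $3\ell$, so also $\sum_wy_w^2=O(\ell^2Q)$ and $\sum_wr_wy_w=O(\ell Q)$. Hence
\[
\E[(1+c)(Q'-Q)]\le-3Q/\ell+O(Q/N+\ell),\qquad\E(Q'-Q)^2=O(\ell Q+\ell^2).
\]
Moreover,
\[
\gamma=\frac{C(Q'-Q)-C^2(2\ell-1)}{(N-2)^2}+O(\Psi/N).
\]
If $C$ is large and $\eps_0$ is small in terms of $C$, these estimates give $\E[(1+c)\gamma]\le-C\omega$, $\E\gamma^2\le\omega$ and $|\alpha|,|\gamma|\le1$. Taylor expansion now yields
\[
\E[(1+c)\e^{\alpha\pm\gamma}]=1\pm\E[(1+c)\gamma]+O(\omega),
\]
with an implicit constant independent of $C$. Choosing $C$ larger than that constant proves \eqref{eq:induct}.
\end{proof}

\subsection{Choosing the links}

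Keep each link between groups $i$ and $j$ independently with probability $p_{ij}$, where
\[
p_{ii}=\frac{J_iN}{\theta M\Lambda^2},\qquad p_{ij}=\frac{K_{ij}N}{\theta_{ij}\alpha_i\alpha_jM^2\Lambda^2}\quad(i\ne j).
\]
These numbers lie in $[0,1]$, because $N\le\Delta\Lambda^2$ and $M=m^8$. They are chosen so that
\[
W(\sigma)=\exp\Big(\frac1{2N}\sum_{i,j}p_{ij}\theta_{ij}X_iX_j+\sum_ib_i\zeta_i\Big).
\]
Write $\theta_{uv}=\theta_{ij}$ for leaves $u,v$ in groups $i,j$, and similarly for $p_{uv}$. Let
\[
\widehat Z=\E_0\Big[\e^{\sum_ib_i\zeta_i}\prod_{uv\text{ kept}}(1+\theta_{uv}\sigma_u\sigma_v)\Big].
\]
This is a known multiple of an Ising partition function on $F$ with the kept links, so the assumed $\fpras$ estimates it. We compare $\widehat Z$ with $Z^*$ by computing two moments over the matching and the coins.

For the first moment, fix $\sigma$ and apply Lemma~\ref{lem:pairing} with $c_{uv}=p_{uv}\theta_{uv}\sigma_u\sigma_v$. For the second, fix $\sigma,\tau$ and apply it with
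\[
c_{uv}=p_{uv}\big[(1+\theta_{uv}\sigma_u\sigma_v)(1+\theta_{uv}\tau_u\tau_v)-1\big]\in[-1,3].
\]
Let $Y_i$ be the sum of $\sigma_v\tau_v$ over the leaves of group $i$. In both cases, the row sums are at most $3+\sum_i(|X_i(\sigma)|+|X_i(\tau)|+|Y_i|)$ in absolute value. The omitted diagonal changes $S/(2N)$ by $O(\ell/N)$. In the second case, $S/(2N)$ also contains the term $\frac1{2N}\sum_{i,j}p_{ij}\theta_{ij}^2Y_iY_j$. Therefore the averaged weights equal $W(\sigma)$ and $W(\sigma)W(\tau)$ respectively, up to factors between $\e^{-\Gamma}$ and $\e^{\Gamma}$. Here, for a suitable constant $C'$,
\[
\Gamma=C'\Big[\frac{\ell m}n\Big(1+\sum_i\frac{X_i(\sigma)^2+X_i(\tau)^2}n\Big)+m\sum_i\frac{Y_i^2}n\Big].
\]

First let $\sigma,\tau$ be independent zero-field samples on $F$. By \eqref{eq:growth}, each $X_i$ is sub-Gaussian with variance parameter $O(Mn)$. The product $\sigma\tau$ is a zero-field Ising model on $F$ with parameter $\theta^2$. The martingale argument for \eqref{eq:growth} shows that $Y_i$ is sub-Gaussian with variance parameter
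\[
M\sum_{j=0}^kd^j(d\theta^2)^{2(k-j)}\le Mn^{1-c_0},
\]
where we used \eqref{eq:params}. Also $\ell m/n\le m^{-30}$. So $\Gamma$ is $O(m^{-30})$ plus a sum of $3m$ squares of sub-Gaussian variables, each with variance parameter $O(m^{-22})$. H\"older's inequality gives $(\E_0\otimes\E_0)\,\e^{m^{20}\Gamma}\le2$.

Now let $\E_*$ denote expectation after reweighting both copies by $W/Z^*$. Jensen's inequality gives $Z^*\ge1$. We also have $\E_0W^2\le\e^{O(mM)}$. Indeed, for some constant $B$,
\[
W^2\le\exp\Big(2m^2+B\sum_i\frac{X_i^2}{M\Lambda^2}\Big).
\]
The $i$th factor has expectation $\E\,\e^{M\lambda_i(y)}$, where $y$ is a centered Gaussian of variance $2B/M$. This is $\e^{O(M)}$, since \eqref{eq:growth} with a large constant $j$ gives $\lambda_i(y)\le O(1)+y^2/(8B)$.

By Cauchy--Schwarz, $\E_*\e^{m^{20}\Gamma/2}\le\e^{O(m^9)}$. Jensen's inequality then gives $\E_*\e^{\pm\Gamma}=1+O(m^{-11})$. Consequently,
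\[
\E\widehat Z=(1+O(m^{-11}))Z^*,\qquad\E\widehat Z^2=(1+O(m^{-11}))(Z^*)^2.
\]
By Chebyshev's inequality, $\widehat Z=(1+O(1/m))Z^*$ with probability $1-o(1)$.

The reduction repeats the construction until $G$ is simple, stopping after $m$ attempts. The events of probability $1-o(1)$ above keep that property under this conditioning, and $G$ is uniform. So, with probability $1-o(1)$, the $\fpras$ is also valid on $G$. We amplify its success probability by taking medians, estimate $\widehat Z$ within a factor $1\pm1/m$, and recover $Z_{K,b}$ from \eqref{eq:Zstar}. This proves Lemma~\ref{lem:sim}.\qed

\end{document}
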